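\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\gl}{\lambda}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sm}{\setminus}
\newcommand{\sd}{\,\triangle\,}

\begin{document}

\begin{center}
{\Large\bf The Threshold of Random $k$-SAT for Stable Algorithms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\mn{\bf Abstract.} An algorithm for the random $k$-SAT problem is stable if replacing one clause changes, on average, $o(n)$ of the $n$ output values. Local algorithms and polynomials of degree $o(n)$ are examples. We show that the largest clause density at which a stable algorithm can come close to a satisfying assignment is
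$$\frac{2^k}{k}\big(\log k+\log\log k+O(1)\big).$$
Both terms agree with the clustering threshold predicted in statistical physics. The earlier bounds, due to Coja-Oghlan and to Bresler and Huang, differed by a factor of about $4.911$.

\mn For the lower bound we give a polynomial time algorithm that finds satisfying assignments beyond density $2^k\log k/k$. The upper bound follows from a deterministic lemma on paths in the discrete cube.

\section{Introduction}

A random $k$-SAT formula $\Phi$ on $n$ Boolean variables is a conjunction of $m$ independent clauses, each a disjunction of $k$ independent uniform literals. Its density is $m/n$. Two questions have guided the study of such formulas: up to what density does a satisfying assignment exist, and up to what density can one be found efficiently?

The first question is now well understood. Achlioptas and Peres \cite{AP} showed that satisfiability is lost at density $2^k\log 2-O(k)$. Ding, Sly and Sun \cite{DSS} identified the threshold for large $k$, and Carenini \cite{Ca} proved that it exists for every $k$. This paper concerns the second question. We write
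$$m=\lfloor \gl 2^k n/k\rfloor .$$
Given an assignment, a variable {\em supports} a clause if its literal is the only true literal of the clause. For a fixed assignment, the number of clauses supported by a variable is asymptotically Poisson with mean $\gl$.

\mn{\bf Algorithms.} The pure literal algorithm was studied by Broder, Frieze and Upfal \cite{BFU}. Using the Poisson cloning model, Kim \cite{Kim} gave a precise description of its phase transition. It occurs when the mean degree of a literal is
$$\gl_{\rm crt}(k)=\min_{\rho>0}\frac{\rho}{(1-e^{-\rho})^{k-1}}=\log k+\log\log k+O(1).$$
The unit clause algorithm and its relatives \cite{CF,CR,FS} reach densities of order $2^k/k$, that is, $\gl=\Theta(1)$. Coja-Oghlan \cite{CO} gained a factor $\log k$ with the algorithm {\tt Fix}, which succeeds for $\gl\le(1-o_k(1))\log k$. To our knowledge, no polynomial time algorithm has been proved to go further for large $k$.

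A reason for this barrier was proposed in statistical physics \cite{KMRSZ,MRS}. The set of solutions is predicted to break into clusters at $\gl=\log k+\log\log k+O(1)$. Achlioptas and Coja-Oghlan \cite{AC} proved that it shatters from $\gl=(1+o_k(1))\log k$ on. Clustering is a property of typical solutions, however, and an algorithm is free to look for atypical ones.

\mn{\bf Stable algorithms.} Some particular algorithms are known to fail not far above the barrier, among them {\tt Walksat} \cite{CHH} and a version of survey propagation guided decimation \cite{He}. For whole classes of algorithms, the main tool is the overlap gap method of Gamarnik and Sudan \cite{GS1,GS2}, developed further in \cite{RV,GJW,We}. With it Bresler and Huang \cite{BH} proved hardness for low degree polynomials when $\gl\ge\kappa\log k$ with $\kappa>\kappa^*\approx4.911$. They also showed that such polynomials can simulate the main part of {\tt Fix}, and left open the problem of closing the gap. Huang and Sellke \cite{HS} showed that, in the same range, polynomials of degree $o(n)$ succeed with probability $o(1)$.

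What these arguments use is that the output depends continuously on the input. Let $\A$ map formulas to assignments in $\{\pm1\}^n$, possibly with the help of a random seed. No bound on its running time is assumed. Let $\Phi'$ be obtained from $\Phi$ by replacing a uniformly chosen clause by a new random clause. We call $\A$ {\em stable} if the expected Hamming distance between $\A(\Phi)$ and $\A(\Phi')$, computed with the same seed, is $o(n)$.

\mn{\bf Convention:} The integer $k$ is large and fixed, $\gl$ is fixed, and $n\to\infty$. We write whp for `with probability tending to $1$', and
$$L=\log k,\qquad L_2=\log\log k .$$
Rounding of numbers of order $n$ is ignored.

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following holds for all large $k$.

\mn Subcritical Phase: If $\gl\le\log k+\log\log k-C$, then a randomized polynomial time algorithm finds a satisfying assignment of $\Phi$ whp. Whp this assignment is within Hamming distance $e^{-k^{1/4}}n$ of the output of a stable algorithm.

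\mn Supercritical Phase: If $\gl\ge\log k+\log\log k+C$ and $\A$ is stable, then whp every assignment within Hamming distance $n/(k\log k)$ of $\A(\Phi)$ violates more than $n/k^2$ clauses.
\end{thm}

Thus the threshold for stable algorithms is $\gl=\gl_{\rm crt}(k)+O(1)$. It is Kim's critical value, with the degree of a literal replaced by the number of clauses that a variable supports.

For polynomials, encode $\Phi$ by the indicators of which literal occupies each position of each clause.

\begin{cor}\label{poly}
Let $\gl\ge\log k+\log\log k+C$, and let $f=(f_1,\dots,f_n)$ consist of polynomials of degree $o(n)$ with $E\|f(\Phi)\|_2^2=O(n)$. Then whp there is no assignment $y$ that violates at most $n/k^2$ clauses and has $y_vf_v(\Phi)\ge1$ for all but $n/(k\log k)$ variables $v$.
\end{cor}

\mn{\bf Where the threshold comes from.} A variable that supports no clause can be flipped at no cost. Only about $e^{-\gl}n$ variables are of this kind. Each flip, however, relieves about $k\gl$ variables of one supported clause, and so produces about $k\gl e^{-\gl}$ new such variables. If this number is large, the flipping sustains itself until almost every clause is satisfied.

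In the other direction, a stable algorithm run on a slowly changing formula traces a path of solutions. Suppose the path flips $\theta n/k$ new variables in each step. Describing a step takes entropy about $\theta(\log(k/\theta)+1)n/k$. The step excludes about $\gl(1-e^{-\theta})n/k$ further clauses in expectation. For $\theta=1/L$ the second quantity is the larger as soon as $\gl\ge L+L_2+O(1)$, and then no such path exists. A general path also flips old variables back and forth, which costs entropy and may exclude nothing. The main lemma shows that every path that travels far enough contains a set of points for which this cost is recovered. The points are chosen at last exit times, with thresholds arranged like the marks on a ruler.

\medskip
Section \ref{model} sets up a Poisson model, and Section \ref{alg} proves the subcritical part of Theorem \ref{main}. Section \ref{ld} contains a large deviation inequality for sets of solutions. The main lemma is proved in Section \ref{ruler} and applied to stable algorithms in Section \ref{fail}. Section \ref{rem} contains closing remarks.

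\section{The Poisson Model}\label{model}

In this section and the next we fix $\gl=L+L_2-12$ and $\alpha=\gl2^k/k$, so that
\begin{equation}\label{B}
10^5\le k\gl e^{-\gl}\le 10^6 .
\end{equation}
A {\em type} is an ordered $k$-tuple of literals. In the {\em Poisson formula} each type occurs a Poisson number of times with mean $\alpha n/(2n)^k$, independently of the other types. An input with parameter at most $\gl-1$ can be turned into the Poisson formula, outside an event of probability $o(1)$, by drawing a Poisson total and adding random clauses. It is therefore enough to treat the Poisson formula. If some types are examined, possibly adaptively, then the remaining types keep their joint distribution.

Let $r=\lceil k/10\rceil$.

\begin{lem}\label{hall}
Whp the following holds. Given at most $4^{-11}n$ clauses and $r$ positions in each, one can pick one of these positions in each clause so that the picked variables are distinct.
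\end{lem}

\pf Otherwise, by Hall's theorem, for some $1\le s\le4^{-11}n$ there are a set of $s$ variables and $s$ clauses each having at least $r$ positions in the set. The expected number of such configurations is at most
$$\sum_s\Big(\frac{en}{s}\Big)^s\Big(\frac{e\alpha n2^k(s/n)^r}{s}\Big)^s\le\sum_s\big(4^k(s/n)^{r-2}\big)^s=o(1).$$
\qed

Let $h=\lceil\log_2\gl\rceil+1$. Partition the variables in advance into a set $V$ of size $n/20$, sets $U_j$ of size $2^{-j}n/100$ for $0\le j\le h$, and the remainder $V^*$. Then $|V^*|\ge0.9n$. A type is {\em poor} if fewer than $r$ of its positions hold variables of $V^*$. Any other type is {\em regular} if its variables are distinct, and {\em degenerate} if not.

The expected number of degenerate clauses is $O(1)$. The expected number of poor clauses is at most $\alpha n2^k10^{-0.9k}\le0.51^kn$. In particular, the hypergraph of poor clauses is subcritical.

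\section{The Safe Flip Algorithm}\label{alg}

\mn{\bf The safe flip algorithm}

\mn(a) In each connected component of the poor clauses, match the clauses to distinct variables outside $V^*$, by a rule that depends only on the component. Set each matched variable so as to satisfy its clause, and delete it from $V$ or $U_j$. Set all other variables true.

\mn(b) Let $\Psi$ consist of the regular clauses together with an independent Poisson sample of the poor types that have distinct variables.

\mn(c) Repeat $kn$ times: pick a uniformly random variable, and flip it if it is in $V$, has not been flipped before, and supports no clause of $\Psi$.

\medskip
By Lemma \ref{hall}, whp step (a) is possible and deletes at most $0.6^kn$ variables. (A component with no matching is skipped.) We condition on this step. Then $\Psi$ is a Poisson formula on all types with distinct variables. Call a literal {\em positive} if it is true after (a).

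For $v\in V$ not among the first $i$ flipped variables, let $Y_v(i)$ be the number of clauses of $\Psi$ that $v$ supports after $i$ flips. Let $Y=(Y(i))_{i\ge0}$ be the corresponding process when the flips follow a fixed sequence of variables other than $v$. By symmetry its law depends neither on $v$ nor on the sequence. As in Kim's $\gl$-cell \cite{Kim}, the randomness can be drawn in advance, independently for each variable.

\begin{lem}\label{cell}
The run of step (c) has the same distribution as if the processes $Y_v$, $v\in V$, were independent copies of $Y$ drawn beforehand.
\end{lem}

\pf Fix the sequence of picks. A history of the values $Y_v(j)$, $j\le i$, determines the flips. The history occurs exactly when the counts computed along this fixed sequence of flips take the prescribed values. A type cannot be counted both in $Y_v(j)$ and in $Y_{v'}(j')$ with $v'\ne v$ and $j'\ge j$, since the literal of $v'$ would be a second true literal at time $j$. Different variables therefore count disjoint sets of types. So the probability of the history is the same product over $v$ as for independent copies of $Y$. \qed

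\begin{lem}\label{flips}
Whp step (c) makes at least $n/\sqrt k$ flips, and its output $x$ violates at most $e^{-\sqrt k}n$ clauses of $\Psi$.
\end{lem}

\pf Let $w=10n/(k\gl)$ and fix $i\le n/\sqrt k$. The variable $Y(i)$ is Poisson with mean $\gl-o(1)$. A type counted in $Y(j)$, $j<i$, is also counted in $Y(i)$ exactly when none of its other $k-1$ variables is flipped in between. Hence
$$\Pr[Y(j)=0\mid Y(i)=0]\le(1+o(1))\,g\big((k-1)(i-j)/n\big),\qquad g(z)=e^{-\gl(1-e^{-z})}.$$
Suppose $Y(j)=0$ for some $j\le i-w$, and take the largest such $j$. Either $j=i-w$, or some clause is counted at time $j+1$ and not at time $j$. Given $Y(j)=Y(i)=0$, the latter has probability at most $\gl k/n$. So, given $Y(i)=0$, such a $j$ exists with probability at most
$$2g(9/\gl)+2\gl\int_{9/\gl}^{\sqrt k}g(z)\,dz .$$
We have $g(z)\le e^{-\gl z/2}$ for $z\le1$, $g(z)\le e^{-\gl/2}$ for $z\ge 1$, and $g(z)\le e^{1-\gl}$ for $z\ge\log\gl$. By (\ref{B}) the last display is at most
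$$6e^{-4.5}+2\gl e^{-\gl/2}\log\gl+2\gl\sqrt k\,e^{1-\gl}<1/2 .$$

Call $v\in V$ {\em $i$-ready} if $Y_v(i)=0$ and $Y_v(j)>0$ for all $j\le i-w$. In the model of Lemma \ref{cell} the number of $i$-ready variables is binomial with mean at least $e^{-\gl}n/50\ge3w$. Whp it is at least $2w$ for all $i\le n/\sqrt k$. An $i$-ready variable can be among the first $i$ flips only if it is one of the last $w$ of them. So, until $n/\sqrt k$ flips have been made, each pick results in a flip with probability at least $w/n$. As $kw\ge 2n/\sqrt k$, the first claim follows.

A flip never violates a satisfied clause. The clauses violated by $x$ are thus those with no positive literal and no flipped variable. Their types have not been examined, so their number is Poisson with mean at most $(\gl/k)(1-k^{-1/2})^kn$. \qed

\begin{lem}\label{stab}
The safe flip algorithm is stable.
\end{lem}

\pf Consider paths in $\Psi$ that start at a given variable $v$ and whose variables are picked in step (c) at decreasing times. The value $x_v$ is determined by the variables on such paths, their clauses, and the picking times and poor components of the variables in those clauses. The expected number of such paths of length $j$ is at most $(k^2\alpha)^jk^{j+1}/(j+1)!$, and the poor components are subcritical. So for every $\varepsilon>0$ there is a radius such that, with probability at least $1-\varepsilon$, the neighborhood of $v$ of this radius determines $x_v$. A random clause, or its replacement, meets this neighborhood with probability $o(1)$. \qed

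It remains to repair $x$. The levels below follow the usual recursion for unfrozen variables (see \cite{Se}), and the final matching is as in \cite{CO}. From now on `true' and `supports' refer to $x$ and $\Psi$. Step (c) has not examined any type with a true literal on a variable outside $V$. Thus the variables outside $V$ support independent Poisson sets of clauses, of mean size at most $\gl$, and the other variables of these clauses are uniform.

Put $H_{-1}=\emptyset$. For $0\le j\le h$, let $H_j$ be the set of $v\in U_j$ that support at most $2\gl$ clauses, each of which contains a variable of $H_{j-1}$.

\begin{lem}\label{help}
Whp $|H_h|\ge k^{-2/3}n$.
\end{lem}

\pf Let $\beta_j=k|H_j|/n$. Given $H_{j-1}$, the variables of $U_j$ belong to $H_j$ independently, each with probability at least $\frac12\exp(-\gl e^{-\beta_{j-1}/2})$. So whp
\begin{equation}\label{rec}
\beta_j\ge\frac{2^{-j}k}{1000}\exp(-\gl e^{-\beta_{j-1}/2})\qquad(0\le j\le h).
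\end{equation}
With (\ref{B}) this gives $\gl\beta_j\ge100\cdot2^{-j}\exp(\gl\min\{\beta_{j-1},1\}/3)$. By induction $\gl\beta_j\ge\min\{100\cdot2^j,\gl\}$, and so $\beta_{h-1}\ge1$. Now (\ref{rec}) yields $\beta_h\ge ke^{-0.61\gl}/(4000\gl)\ge k^{1/3}$. \qed

For each clause supported by a variable of $H_j$, fix one of its variables in $H_{j-1}$ as its {\em helper}. For a clause supported by a variable of $V^*$, fix a helper in $H_h$ if the clause contains one. The {\em tree} of $v\in H_j$ consists of $v$ and the trees of the helpers of the clauses that $v$ supports. It has at most $(2\gl)^{h+1}\le k$ elements.

\mn{\bf The repair process}: We keep a growing set of {\em marked} clauses, and fix $r$ positions holding variables of $V^*$ in each of them. Let $Z$ be the set of variables in these positions. Let $G$ be the union of the trees of the helpers of clauses supported by variables of $Z$, and let $D=Z\cup G$. Initially, mark
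\begin{itemize}
\item the degenerate clauses,
\item the regular clauses violated by $x$,
\item the regular clauses that are supported by a variable of $V^*$ and have no helper.
\end{itemize}
Then repeatedly mark all regular clauses that have at least two true literals, all on variables of $D$, and update $D$. When nothing changes any more, flip the variables of $G$, and satisfy the marked clauses by distinct variables of $Z$.

\mn{\bf Proof of Theorem \ref{main}, Subcritical Phase.} Let $\delta=e^{-k^{1/4}}$. By Lemma \ref{help}, the number of clauses that are supported by a variable of $V^*$ and have no helper is Poisson with mean at most $\gl ne^{-k^{1/3}/2}$. With Lemma \ref{flips}, whp at most $\delta^2n$ clauses are marked initially. Whp the variables of $V^*$ that support more than $k$ clauses support at most $e^{-k}n$ clauses in all. Hence, when $a$ clauses are marked,
\begin{equation}\label{D}
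|D|\le2k^3a+ke^{-k}n .
\end{equation}
The types examined in the later rounds have at least two true literals, all outside $V$. They played no part in the construction so far. The types examined while $|D|\le\delta n$ have total mean at most
$$\alpha2^{-k}n\sum_{j\ge2}\binom kj\delta^j\le k\gl\delta^2n .$$
The number of clauses found among them is dominated by a Poisson variable with this mean, so whp it is at most $2k\gl\delta^2n$. By (\ref{D}) and induction on the rounds, $|D|\le\delta n$ and $a\le\delta n$ throughout. Lemma \ref{hall} provides the final matching.

The poor clauses stay satisfied, since the variables deleted in (a) never change. The marked clauses are satisfied by the matching. Any other clause either has a true literal outside $D$, which is not changed, or is supported by a variable of $D$. In the second case it has a helper in $G$, and flipping the helper satisfies it. Thus the result is a satisfying assignment within Hamming distance $\delta n$ of $x$. Lemma \ref{stab} completes the proof, for any $C\ge13$. \qed

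\section{A Large Deviation Inequality}\label{ld}

From now on $\gl_0=L+L_2+C_0$, where $C_0$ is an absolute constant chosen in Section \ref{ruler}. Sets of variables are measured by their {\em mass} $\mu(X)=k|X|/n$. The {\em distance} $d(x,y)$ of two assignments is the mass of the set $x\sd y$ of variables on which they differ.

Let $v_1,\dots,v_k$ be independent uniform variables, called the {\em sample}. The {\em trace} of an assignment $x$ is $(x_{v_1},\dots,x_{v_k})$. For a set $S$ of assignments, let $N(S)$ be the expected number of distinct traces of its members. Let $H(S)$ be $k$ times the Shannon entropy of the vector $(x_v)_{x\in S}$ for a uniform variable $v$. The {\em gain} of $S$ is
$$\Gamma(S)=\gl_0N(S)-H(S).$$

Two assignments at distance $d$ have the same trace with probability at most $e^{-d}$. Hence
\begin{equation}\label{far}
N(S\cup S')\ge N(S)+N(S')-|S||S'|e^{-d(S,S')}.
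\end{equation}
Next, let $p\in S$, and let $q(v)\in(0,1/2]$ depend only on $(y_v)_{y\in S}$. If we predict that $x_v\ne p_v$ with probability $q(v)$, then Gibbs' inequality gives
\begin{equation}\label{code}
H(S\cup\{x\})-H(S)\le\int_{x\sd p}\log\frac1q\,d\mu+2\int q\,d\mu .
\end{equation}

Let $\Phi_0$ be a random formula with $m$ clauses. For $1\le t\le n$, let $\Phi_t$ be obtained from $\Phi_{t-1}$ by replacing the clauses with certain prescribed indices by new independent clauses. The following first moment bound is of the kind used in \cite{BH}.

\begin{lem}\label{first}
Let $\gl\ge\gl_0+1$. With probability at least $1-e^{-n/3}$, there is no set $S$ with $|S|\le2kL^5$ and $\Gamma(S)\ge k$ each of whose members violates at most $n/k^2$ clauses of some $\Phi_t$.
\end{lem}

\pf Fix $S$ and a time for each member. Call an index $j\le m$ {\em hit} if some member violates the $j$th clause of its formula. Different indices are hit independently. Split $S$ into groups $S'$ whose formulas share the $j$th clause. That clause is violated by a member of $S'$ with probability $2^{-k}N(S')$, independently for different groups. As $N$ is subadditive, $j$ is hit with probability at least $1-\exp(-2^{-k}N(S))$. The number $\xi$ of hit indices therefore satisfies
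$$E[k^{-\xi}]\le\exp\big(-(1-2/k)2^{-k}N(S)m\big)\le\exp\big(-\gl_0N(S)n/k+O(1)\big).$$
If every member violates at most $n/k^2$ clauses, then $\xi\le2L^5n/k$. By Markov's inequality this has probability at most $\exp(2L^6n/k-\gl_0N(S)n/k+O(1))$.

Both $N(S)$ and $H(S)$ depend only on the empirical distribution of the vectors $(x_v)_{x\in S}$. There are $n^{O(1)}$ choices of this distribution and of the times, and at most $e^{H(S)n/k}$ sets have a given distribution. The total probability is at most $n^{O(1)}\exp(2L^6n/k-n)$. \qed

\section{The Ruler Process and Main Lemma}\label{ruler}

A {\em path} is a sequence of assignments, called {\em points}, in which consecutive points are at distance at most $3/L$. No formula appears in this section.

\begin{lem}\label{mainl} (Main lemma)
Let $y_0,\dots,y_{k\tau}$ be a path such that $d(y_{j\tau},y_t)\ge k/5$ whenever $1\le j\le k$ and $t\le(j-1)\tau$. Then there is a set $S$ of its points with $|S|\le2kL^5$ and $\Gamma(S)\ge k$.
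\end{lem}

The set is built in batches. Fix a base point $z$, and identify a point with the set of variables on which it differs from $z$. Thus $z=\emptyset$. Let $K\ge6$ be an absolute constant to be chosen, and put
$$u=K/L,\qquad\theta_\ell=2^\ell u,\qquad W=L_2^5 .$$
Let $J_0$ and $J$ be the least integers with $2^{J_0}\ge L_2^6$ and $8^Ju\ge L_2^4$, and let $M=8^J$. For large $k$,
\begin{equation}\label{par}
J_0<J,\qquad8^{J_0}\le8L_2^{18},\qquad L_2^4\le Mu\le8L_2^4,\qquad\theta_J\le L^{-1/2}.
\end{equation}

\begin{lem}\label{batch}
Let $S$ be a set of at most $L^5$ points that contains $z$ and whose union has mass at most $L^4$. Let $X(0)=z,X(1),\dots,X(t^*)$ be a path, where $t^*$ is the first time at which its distance from $S$ is at least $W$. Then one can add at most $M$ points of the path to $S$ so that $\Gamma$ increases by at least $1$ and the mass of the union increases by at most $2Mu$.
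\end{lem}

The points are chosen in steps $s=0,\dots,M-1$. The {\em level} $\ell(s)$ is the largest $\ell\le J$ such that $8^\ell$ divides $s$. An {\em $i$-block} is an interval of steps $[j8^i,(j+1)8^i)$. Its first step has level at least $i$, and its other steps have level less than $i$. A step is {\em coarse} if its level is at least $J_0$, and {\em fine} otherwise.

\mn{\bf The ruler process}: Let $t_{-1}=0$, and let $T_{-1}$ be the union of the points of $S$. Step $s$ is as follows.

\mn(a) If $s$ is coarse, its {\em horizon} $h_s$ is $t^*$. If $s$ is fine, let $s'$ be the last coarse step before it. Then $h_s$ is the first time $t\ge t_{s'}$ with $d(X(t),X(t_{s'}))\ge L^{-1/2}$, or $t^*$ if there is no such time.

\mn(b) Let $t_s$ be the least $t\in[t_{s-1},h_s]$ such that
$$\mu(X(t')\sm T_{s-1})\ge\theta_{\ell(s)}\quad\mbox{for all }t'\in[t,h_s].$$
If there is such a $t$, the step is {\em proper}. Otherwise put $t_s=h_s$.

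\mn(c) Put $X_s=X(t_s)$ and $T_s=T_{s-1}\cup X_s$. The variables of $T_s\sm T_{s-1}$ are {\em born} at step $s$.

\medskip
Let $f_s$ be the mass born at step $s$, and let $F=\sum_sf_s$. We have $X(t_{s-1})\subseteq T_{s-1}$, and the path moves by at most $u/2$ at a time. So $f_s\le\frac32\theta_{\ell(s)}$ for every step, and $f_s\ge\theta_{\ell(s)}$ for proper steps. At most $8^{-\ell}M$ steps have level $\ell$, and hence
\begin{equation}\label{fs}
F\le2Mu,\qquad\sum_sf_s^2\le5Mu^2 .
\end{equation}

Each $X_s$ has a {\em parent} $P_s$. If $s$ is fine, $P_s$ is a nearest point among those chosen earlier in the $(\ell(s)+1)$-block of $s$. If $s$ is coarse, $P_s$ is a nearest point of $S\cup\{X_0,\dots,X_{s-1}\}$. Put
$$R_s=d(X_s,P_s),\qquad R=\sum_{s\ge1}R_s .$$
For coarse $s$ we have $R_s\le2W$.

Order the variables of $T_{M-1}$ by age. Those of $T_{-1}$ are the oldest, the others follow in order of birth, and ties are broken arbitrarily. For a point $X$ and $a\in X$, let $X^{\ge a}$ consist of $a$ and the younger elements of $X$. If $a$ is born at step $s$, write $B_a=X_s$ and $f(a)=f_s$, so that $\mu(B_a^{\ge a})\le f(a)$. Let $V_a$ be the set of variables $b$ older than $a$ such that
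$$b\in X\sd B_a\quad\mbox{for some chosen point $X$ with $a\in X$ and $\mu(X^{\ge a})\le1$.}$$
Finally, let
$$\Delta=\int_{T_{M-1}\sm T_{-1}}\big(\min\{\mu(V_a),1\}+f(a)\big)\,d\mu(a).$$

The quantity $\Delta$ measures how much old variables move while young ones are present. The next two lemmas show that such movement creates traces, and that it accounts for nearly all movement.

\begin{lem}\label{traces}
Adding $X_0,\dots,X_{M-1}$ to $S$ increases $N$ by at least $F+\Delta/30-10Mu^2$.
\end{lem}

\pf The trace of a point is given by its intersection with the sample. Classify traces by their youngest element. If this element was born in the process, then the trace is not that of a point of $S$.

Fix a variable $a$ born in the process. With probability at least $\frac kn(1-f(a))$, one member of the sample is $a$ and the others avoid $B_a^{\ge a}$. Then $a$ is the youngest element of the trace of $B_a$.

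Take $V'\subseteq V_a$ of mass $\min\{\mu(V_a),1\}$. For each $b\in V'$, fix a point $X_{(b)}$ as in the definition of $V_a$. Suppose that one member of the sample is $a$, another is some $b\in V'$, and the rest avoid $V'\cup B_a^{\ge a}\cup X_{(b)}^{\ge a}$. Then $B_a$ and $X_{(b)}$ have different traces, both with youngest element $a$. This event has probability at least
$$\frac kn\cdot\frac{k-1}{k}\,\mu(V')\Big(1-\frac3k\Big)^{k-2}\ge\frac kn\cdot\frac{\mu(V')}{30}.$$
Summing over $a$, the increase of $N$ is at least $F+\Delta/30-2\sum_sf_s^2$. Now use (\ref{fs}). \qed

For a block $I$, let $O_I$ be the set of variables that belong to $T_{-1}$ or are born before $I$, and on which the points $X_s$, $s\in I$, do not all agree.

\begin{lem}\label{move}
For $0\le\ell<J$ and $1\le i\le J_0$,
\begin{equation}\label{m1}
\sum_{s:\,\ell(s)=\ell}\min\{R_s,1\}\le\frac{14\Delta}{2^\ell u}+\frac{3Mu}{4^\ell},
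\end{equation}
\begin{equation}\label{m2}
\sum_{i\mbox{\scriptsize-blocks }I}\mu(O_I)\le\frac{4\Delta}{2^iu}.
\end{equation}
\end{lem}

\pf Let $\ell(s)<i\le J$, and let $s'$ be the first step of the $i$-block of $s$. Then $t_{s'}\le t_s\le h_{s'}$. Suppose $X_s\ne X_{s'}$. Then $s'$ is proper, so $\mu(X_s\sm T_{s'-1})\ge\theta_i$. Since $f_s\le\frac34\theta_i$, the elements of $X_s$ born in the steps $s',\dots,s-1$ have mass at least $\theta_i/4$. Let $A_{s,i}$ consist of the youngest of these, with total mass $\theta_i/4$. For $a\in A_{s,i}$, the point $B_a$ was chosen earlier in the same $i$-block, and
\begin{equation}\label{young}
\mu(X_s^{\ge a})\le f_s+\theta_i/4\le1 .
\end{equation}

For (\ref{m1}), let $s$ have level $\ell$ and $R_s>0$, and take $i=\ell+1$. For $a\in A_{s,\ell+1}$ we have $X_s\sd B_a\subseteq V_a\cup X_s^{\ge a}\cup B_a^{\ge a}$. By the choice of the parent and (\ref{young}),
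$$R_s\le d(X_s,B_a)\le\mu(V_a)+3\theta_\ell+f(a).$$
So the integrand of $\Delta$ is at least $\min\{R_s,1\}-3\theta_\ell$ on $A_{s,\ell+1}$, a set of mass $\theta_\ell/2$. A variable lies in at most seven of these sets, because the $(\ell+1)$-block of its birth has seven steps of level $\ell$. Summing over $s$ gives (\ref{m1}).

For (\ref{m2}), let $I$ be an $i$-block and $b\in O_I$. Let $X_s$ be the first point of $I$ that differs at $b$ from the first point of $I$. Then $b\in V_a$ for every $a\in A_{s,i}$. Consequently
$$\int_{a\mbox{\scriptsize\ born in }I}\mu(V_a\cap O_I)\,d\mu(a)\ge\frac{\theta_i}{4}\,\mu(O_I).$$
All points of a $J_0$-block are within distance $2L^{-1/2}$ of its first point. So $\mu(O_I)\le1$ by (\ref{par}), and $\mu(V_a\cap O_I)\le\min\{\mu(V_a),1\}$. Summing over $I$ gives (\ref{m2}). \qed

In the rest of this section the constants in $O(\cdot)$ are absolute. In particular they do not depend on $K$ or $C_0$, once $k$ is large enough. Put
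$$\Sigma=\Delta/u+Mu .$$
Fine steps have $R_s\le1$, and coarse steps have $R_s\le2W\min\{R_s,1\}$. As $2^{J_0}\ge WL_2$, (\ref{m1}) yields
\begin{equation}\label{len}
\sum_{s\mbox{\scriptsize\ fine}}(\ell(s)+1)R_s+L_2\sum_{s\ge1\mbox{\scriptsize\ coarse}}R_s=O(\Sigma),\qquad\mbox{and so}\qquad R=O(\Sigma).
\end{equation}

\begin{lem}\label{entropy}
If $R_0\le L_2^2$, then adding $X_0,\dots,X_{M-1}$ to $S$ increases $H$ by at most $(L+L_2)F+O(\Sigma)$.
\end{lem}

\pf Let $s$ be fine and $\ell(s)<i\le J_0$. Let $Q_{s,i}$ be the set of variables that were born at an earlier step of the $i$-block of $s$, or on which the earlier points of this block do not all agree. These sets increase with $i$. We add the points in order, and apply (\ref{code}) with $p=P_s$ and
$$q_s(v)=\begin{cases}u/k&\mbox{if }v\notin T_{s-1},\\ 16^{-i}&\mbox{if $s$ is fine and $i$ is least with }v\in Q_{s,i},\\ L^{-5}&\mbox{for all other }v\in T_{s-1}.\end{cases}$$

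Consider the second term of (\ref{code}). As $\mu(T_{s-1})\le2L^4$, the first and third cases contribute $O(u)$ per step. For $i\le J_0$, every point of an $i$-block $I$ but the first has its parent in $I$. So $\mu(Q_{s,i})$ is at most the mass born in $I$ plus the sum of $R_{s'}$ over the steps $s'$ of $I$ other than the first. Hence the second case contributes at most $2\sum_i16^{-i}8^i(F+R)=O(\Sigma)$ in total.

For the first term, consider a pair $(s,b)$ with $b\in X_s\sd P_s$. There are four cases.

\mn(i) The variable $b$ is born at step $s$. These pairs contribute $F\log(k/u)\le(L+L_2)F$.

\mn(ii) The step $s$ is coarse and $b\in T_{s-1}$. These pairs contribute at most $5L_2\sum_{s\mbox{\scriptsize\ coarse}}R_s$. This is $O(\Sigma)$ by (\ref{len}), since $L_2R_0\le L_2^3\le Mu$.

\mn(iii) The step $s$ is fine and $b\in Q_{s,\ell(s)+1}$. These pairs contribute at most $3\sum_{s\mbox{\scriptsize\ fine}}(\ell(s)+1)R_s=O(\Sigma)$.

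\mn(iv) The step $s$ is fine and $b\in T_{s-1}\sm Q_{s,\ell(s)+1}$. Let $i\le J_0$ be largest with $b\notin Q_{s,i}$, and let $I$ be the $i$-block of $s$. Then $b\in O_I$, and $s$ is the first step of $I$ at which $b$ changes. So $I$ and $b$ determine $s$. The weight $\log(1/q_s(b))$ is at most $3(i+1)$ if $i<J_0$, and equals $5L_2$ if $i=J_0$. By (\ref{m2}) these pairs contribute $O(\Delta/u)$. \qed

\noindent{\bf Proof of Lemma \ref{batch}.} The bound on the mass is (\ref{fs}). Suppose first that $R_0>L_2^2$. In this case we add only $X_0$. By (\ref{far}), $N$ increases by at least $1-L^5e^{-L_2^2}\ge1/2$. By (\ref{code}) with $q=q_0$, the increase of $H$ is at most
$$\tfrac32(L+L_2)\theta_J+10L_2W+O(u)\le L/4 .$$
So $\Gamma$ increases by at least $L/4$.

Suppose now that $R_0\le L_2^2$, and add all the chosen points. Let $C_1$ be the absolute constant implicit in Lemma \ref{entropy}, and choose $K=30(C_1+1)$. Since $L\le\gl_0\le2L$ and $Lu=K$, Lemmas \ref{traces} and \ref{entropy} show that $\Gamma$ increases by at least
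\begin{equation}\label{gain}
C_0F+\Delta/u-C_2Mu,\qquad\mbox{where }C_2=C_1+20K .
\end{equation}
Choose $C_0=2(C_2+1)$. If $F\ge Mu/2$, then (\ref{gain}) is at least $Mu\ge1$.

If $F<Mu/2$, then more than half of the steps are not proper. We claim that $R\ge L_2Mu/9$. If some $t_s$ equals $t^*$, follow parents from $X_s$ until $X_0$ or a point of $S$ is reached. This gives $R\ge W-L_2^2$, and the claim follows from (\ref{par}). Otherwise every step that is not proper is fine, and its point is at distance at least $L^{-1/2}$ from the first point of its $J_0$-block. At least half of the $J_0$-blocks contain such a step. Following parents inside each of them gives $R\ge\frac12 8^{-J_0}ML^{-1/2}$, and the claim follows again.

By the claim and $R=O(\Delta/u+Mu)$, we have $\Delta/u\ge(C_2+1)Mu$ for large $k$. So (\ref{gain}) is at least $Mu$ in this case too. \qed

\begin{cor}\label{window}
A path that starts at $z$ and reaches distance $L^4$ from $z$ contains a set $S'\ni z$ with $|S'|\le L^5$ and $\Gamma(S')\ge\Gamma(\{z\})+L^3$.
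\end{cor}

\pf Start with $\{z\}$ and apply Lemma \ref{batch} $\lceil L^3\rceil$ times, each time to an initial part of the path. After $j\le\lceil L^3\rceil$ applications there are at most $1+jM\le L^5$ points, and their union has mass at most $2jMu\le L^4$. All of them are within distance $2jW\le L^4-W$ of $z$, so the path does reach distance $W$ from them. \qed

\noindent{\bf Proof of Lemma \ref{mainl}.} Let $S_0=\{y_0\}$, so that $\Gamma(S_0)\ge-k$. Suppose $S_{j-1}$ has been chosen among the points up to time $(j-1)\tau$. Let $z$ be the point just after the last time before $j\tau$ at which the path is within distance $4L$ of $S_{j-1}$. From $z$ until time $j\tau$ the path stays at distance more than $4L$ from $S_{j-1}$, and it reaches distance $k/5-4L-1\ge L^4$ from $z$. Apply Corollary \ref{window} to this part of the path, and put $S_j=S_{j-1}\cup S'$.

By (\ref{far}), $N(S_j)\ge N(S_{j-1})+N(S')-1/k$. Conditioning reduces entropy, so
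$$H(S_j)-H(S_{j-1})\le\big(H(S_{j-1}\cup\{z\})-H(S_{j-1})\big)+\big(H(S')-H(\{z\})\big).$$
The first difference on the right is at most $5L^2$, by (\ref{code}) with $q=1/k$. Hence $\Gamma(S_j)\ge\Gamma(S_{j-1})+L^3/2$, and $S=S_k$ is as required. \qed

\section{The Failure of Stable Algorithms}\label{fail}

The output of an algorithm may always stay near one fixed assignment, while the main lemma needs a path that travels far. We therefore randomize the signs of the variables. For $\sigma\in\{\pm1\}^n$, let $\sigma\Phi$ be obtained from $\Phi$ by negating all occurrences of the variables $v$ with $\sigma_v=-1$.

\begin{lem}\label{sign}
Let $\A$ be stable, let $v$ be a uniform variable, and let $\Phi^v$ be obtained from $\Phi$ by negating all occurrences of $v$. Then $E\,d(\A(\Phi),\A(\Phi^v))=o(1)$.
\end{lem}

\pf Replace the clauses containing $v$, one at a time and in random order, by uniform clauses that avoid $v$. Call the result $\Phi^\circ$. The pairs $(\Phi,\Phi^\circ)$ and $(\Phi^v,\Phi^\circ)$ have the same law, so it suffices to bound $E\,d(\A(\Phi),\A(\Phi^\circ))$. Distances are at most $k$ and the number of clauses containing $v$ is asymptotically Poisson, so we may condition on a fixed value of this number.

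When $i$ such clauses remain, the formula is uniform among those in which exactly $i$ clauses contain $v$. Let $\pi_i$ be the probability of this event; it has a positive limit. Averaged over $v$, the law of the current formula, the replaced index and the new clause has density at most $(1+o(1))km/(ni\pi_i)$ with respect to the uniform law. This is bounded in $n$. By stability, each replacement moves the output by an expected distance $o(1)$. \qed

\noindent{\bf Proof of Theorem \ref{main}, Supercritical Phase.} Let $\gl\ge\gl_0+1$. A {\em state} consists of a formula $\Phi$, a uniform $\sigma\in\{\pm1\}^n$ and a seed. Its {\em output} is the coordinatewise product $x=\sigma\cdot\A(\sigma\Phi)$. The state is {\em good} if some $y$ with $d(x,y)\le1/L$ violates at most $n/k^2$ clauses of $\Phi$. Since $\sigma\Phi$ is a uniform formula, we have to show that a random state is good with probability $o(1)$. Suppose instead that this probability is at least $p>0$ for infinitely many $n$.

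Consider the stationary Markov chain that keeps the seed and, in each step, resamples each clause and each sign independently with probability $b/n$. By stability, Lemma \ref{sign} and the triangle inequality, we can let $b\to\infty$ so slowly that one step moves the output by an expected distance $o(1)$. Fix $Q$ with $(km+n)e^{-Q}\le n/20$, and run the chain for $k\tau$ steps, where $\tau=2\lceil Qn/b\rceil=o(n)$. Write $\Phi_t$ and $x_t$ for the formula and the output at time $t$.

Let $\mathcal E$ be the event that all these states are good and that consecutive outputs are at distance at most $1/L$. We bound its probability from below by the positivity argument of \cite{HS}. The transition operator is self-adjoint and positive semidefinite, so two consecutive states are both good with probability at least $p^2$. Let $\mathcal K$ be the operator restricted to transitions between good states whose outputs are at distance at most $1/L$. It is self-adjoint, and $\langle1,\mathcal K1\rangle\ge p^2-o(1)$. As $k\tau$ is even, Jensen's inequality for the spectral measure gives
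\begin{equation}\label{E}
\Pr[\mathcal E]=\langle1,\mathcal K^{k\tau}1\rangle\ge(p^2-o(1))^{k\tau}=e^{-o(n)}.
\end{equation}

Next fix $1\le j\le k$. Condition on the chain up to time $(j-1)\tau$, and on which clauses and signs are resampled in the following $\tau$ steps. With probability $1-e^{-\Omega(n)}$, those that are not resampled involve at most $n/10$ variables. Let $\rho\in\{\pm1\}^n$ be equal to $1$ on these variables. The map $(\Phi,\sigma)\mapsto(\rho\Phi,\rho\sigma)$ preserves the conditional law of the state at time $j\tau$, and it multiplies the output by $\rho$. So $x_{j\tau}$ is conditionally uniform on the other variables, of which there are at least $0.9n$. It follows that, with probability $1-e^{-\Omega(n)}$,
\begin{equation}\label{esc}
d(x_{j\tau},x_t)\ge k/4\quad\mbox{for all $1\le j\le k$ and $t\le(j-1)\tau$.}
\end{equation}

By (\ref{E}), with positive probability $\mathcal E$, (\ref{esc}) and the conclusion of Lemma \ref{first} all hold. In that case choose, for each $t$, an assignment $y_t$ with $d(x_t,y_t)\le1/L$ that violates at most $n/k^2$ clauses of $\Phi_t$. Then $(y_t)$ is a path satisfying the hypothesis of Lemma \ref{mainl}. The set $S$ given by that lemma contradicts Lemma \ref{first}. The theorem follows with $C=\max\{13,C_0+1\}$. \qed

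\noindent{\bf Proof of Corollary \ref{poly}.} Let $\zeta_1,\dots,\zeta_n$ be independent and uniform in $(-1,1)$, and let $\A(\Phi)_v$ be the sign of $f_v(\Phi)-\zeta_v$. If $f$ has degree $D$, each monomial involves at most $D$ clauses. The Efron--Stein decomposition then gives
$$E\|f(\Phi)-f(\Phi')\|_2^2\le\frac{2D}{m}\,E\|f(\Phi)\|_2^2=o(n).$$
The expected Hamming distance between $\A(\Phi)$ and $\A(\Phi')$ is at most $\frac12E\|f(\Phi)-f(\Phi')\|_1$, which is $o(n)$ by the Cauchy--Schwarz inequality. So $\A$ is stable. Since $\A(\Phi)_v=y_v$ whenever $y_vf_v(\Phi)\ge1$, Theorem \ref{main} applies. \qed

\section{Closing Remarks}\label{rem}

Theorem \ref{main} leaves a window of bounded width in $\gl$. We have not tried to optimize the constants, and the proof requires $k$ to be very large. It would be interesting to know whether the $O(1)$ term has a limit as $k\to\infty$, and on which side of the clustering threshold that limit lies.

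The supercritical part says nothing about unstable algorithms. Gaussian elimination for random linear equations shows that these can be much stronger in other problems. For random $k$-SAT, the theorem shows that an algorithm succeeding beyond $\log k+\log\log k+C$ must, for infinitely many $n$, change a positive fraction of its output on average when a single clause is replaced.

The main lemma concerns only paths in the cube, and the constraints enter only through Lemma \ref{first}. We therefore expect the method to apply to other Boolean problems with long constraints, such as not-all-equal satisfiability and hypergraph $2$-coloring.

\end{document}
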